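\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\err}{err}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Phase transition of the nuclear norm in random tensors with extensively many spikes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a symmetric $p$-tensor on $\R^N$, $p\geq3$, that is the sum of $k$ independent spherical spikes and Gaussian noise. Let $n\sim N^p/p!$ be the number of its free entries. We determine how many spikes can be recovered by the tensor nuclear norm, the convex relaxation of the rank. The transition occurs at $kN/n=1/(1+E_0^2)$, where $E_0$ is the ground state energy of the spherical pure $p$-spin model. Below this rank, every optimal decomposition recovers the spikes to any prescribed accuracy once the signal-to-noise ratio exceeds a constant. Above it, accurate recovery fails even without noise. The critical rank is a fixed fraction of the generic rank; for $p=3$ it is about $0.0445N^2$, whereas earlier guarantees for the nuclear norm stopped below $N^{3/2}$. Below the critical rank we also show that $(1+E_0^2)kN$ Gaussian measurements are asymptotically necessary and sufficient for nuclear norm minimization. As a byproduct, we find the exact asymptotics of the nuclear norm of a Gaussian tensor. The proofs build a dual certificate as a martingale, one spike at a time, and compare it with the $p$-spin model from both sides.
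\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how many rank-one components can be separated from their sum by convex optimization. It helps to look at matrices first. A sum of $k$ rank-one symmetric matrices does not determine its terms unless they are orthogonal, and then $k\leq N$. The orthogonal decomposition is found by principal component analysis, and it attains the nuclear norm of the matrix.

Tensors of order $p\geq3$ have much more room. A symmetric $p$-tensor has $n=\binom{N+p-1}{p}$ free entries, and each rank-one term has $N$ parameters. Apart from a few small cases, a generic sum of $k<n/N$ terms determines them \cite{AH,COV}. The natural scale for $k$ is therefore $N^{p-1}$. This algebraic fact gives no estimator and says nothing about noise.

Chen, Handschy and Lerman \cite{CHL} studied the noisy model with $k$ independent spikes. They located the detection threshold for $k=o(N^{(p-2)/4})$ and the recovery threshold for fixed $k$, and identified both with a critical temperature of the pure $p$-spin model. We keep their scaling of the signal-to-noise ratio (SNR), let $k$ be of order $N^{p-1}$, and study the counterpart of principal component analysis: the decomposition that attains the tensor nuclear norm.

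For sparse vectors and low-rank matrices, the corresponding convex programs have sharp and explicit phase transitions \cite{DT,CRPW,ALMT}. These are computed from an explicit description of the dual ball. For tensors, the dual ball consists of the degree $p$ forms that are bounded by one on the sphere, and no such description exists. To our knowledge no sharp transition has been established for the tensor nuclear norm, and its success on random tensors was known only for ranks far below $N^{p-1}$.

We prove that the transition is at
\[
k=\frac{1}{1+E_0^2}\cdot\frac nN ,
\]
where $E_0$ is the ground state energy of the spherical pure $p$-spin model. The formula says that each spike uses up $(1+E_0^2)N$ of the $n$ available dimensions. Of these, $N$ are its own parameters, and $E_0^2N$ are needed to lift it above the spin glass created by the other spikes. These costs add up exactly, until the whole space is exhausted.

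\section{Main Results}\label{sec2}

Section \ref{sec2.1} fixes the model. Sections \ref{sec2.2}--\ref{sec2.4} state the results, and Sections \ref{sec2.5}--\ref{sec2.7} discuss earlier work and the proofs.

\subsection{Settings and Definitions}\label{sec2.1}

Fix $p\geq3$. Let $\mathcal S$ be the space of real symmetric $p$-tensors on $\R^N$, with the entrywise inner product and its norm $|\cdot|$. Put $n=\dim\mathcal S$ and $m=n/N$. We write $X(x)=\la X,x^{\otimes p}\ra$ and $\|X\|_\infty=\max_{|x|=1}|X(x)|$.

An \emph{atom} is a tensor $\pm x^{\otimes p}$ with $|x|=1$. A \emph{decomposition} of $X$ is a finite sum $X=\sum_jc_jX_j$ with atoms $X_j$ and $c_j>0$. The \emph{nuclear norm} $\|X\|_*$ is the least value of $\sum_jc_j$, and a decomposition attaining it is \emph{optimal}. The norms $\|\cdot\|_*$ and $\|\cdot\|_\infty$ are dual.

Let $u_1,\ldots,u_k$ be uniform on the unit sphere, let $s_1,\ldots,s_k$ be uniform signs, and let $\sqrt N G$ be a standard Gaussian vector in $\mathcal S$, all independent. For $\beta\in(0,\infty]$ set
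\[
U_r=s_ru_r^{\otimes p},\qquad T=\sum_{r=1}^kU_r,\qquad T_\beta=T+\beta^{-1}G.
\]
Then $\beta\sqrt N\,T_\beta$ is the spiked tensor of \cite{CHL} with a spherical prior, signed spikes, and SNR $\beta$. For odd $p$ the signs can be absorbed into the $u_r$. For even $p$ they are needed, since a decomposition with only positive terms is always optimal.

\begin{definition}
For $X\neq0$, let $\err(X)$ be the supremum, over optimal decompositions $X=\sum_jc_jX_j$, of the Wasserstein distance $W_1$ in $(\mathcal S,|\cdot|)$ between $\sum_jc_j\delta_{X_j}/\sum_jc_j$ and $k^{-1}\sum_r\delta_{U_r}$.
\end{definition}

Thus $\err(X)$ is small when almost all spikes are found, with almost the right weights, and little weight is placed elsewhere. It is known \cite{ABC,Subag,CS} that $\E\|G\|_\infty\to E_0$, where
\begin{equation}\label{E0}
E_0^2=\min_{z>0}\Bigl(1+\frac pz\Bigr)\log(1+z).
\end{equation}
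We set
\[
\alpha_c=\frac1{1+E_0^2}.
\]
For $p=3,4,5$ this is approximately $0.267$, $0.237$, $0.219$. We write whp for ``with probability tending to one.''

\subsection{Main Result for Recovery of the Spikes}\label{sec2.2}

\begin{theorem}\label{thm1}
Assume that $kN/n\to\alpha\in(0,\infty)$.
\begin{itemize}
\item[$(i)$] If $\alpha<\alpha_c$, then $\|T\|_*/k\to1$ in probability. For each $\eps>0$ there is $\beta_0<\infty$ such that, for every $\beta\in[\beta_0,\infty]$, $\err(T_\beta)\leq\eps$ whp.
\item[$(ii)$] If $\alpha>\alpha_c$, there is $c>0$ such that whp $\|T\|_*\leq(1-c)k$ and $\err(T_\beta)\geq c$ for all $\beta\in(0,\infty]$.
\end{itemize}
\end{theorem}

\subsection{Main Result for Recovery from Linear Measurements}\label{sec2.3}

Let $W_1,\ldots,W_M$ be independent standard Gaussian vectors in $\mathcal S$, independent of $T$. Consider the program
\begin{equation}\label{program}
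\text{minimize }\|X\|_*\quad\text{subject to}\quad\la W_i,X\ra=\la W_i,T\ra,\quad 1\leq i\leq M.
\end{equation}
Note that $\E|T|^2=k$.

\begin{theorem}\label{thm2}
Assume that $kN/n\to\alpha\in(0,\alpha_c)$ and $M/(kN)\to\mu$.
\begin{itemize}
\item[$(i)$] If $\mu>1+E_0^2$, then whp every minimizer $\hat T$ of \eqref{program} has $|\hat T-T|^2=o(k)$.
\item[$(ii)$] If $\mu<1+E_0^2$, there is $c>0$ such that whp every minimizer has $|\hat T-T|^2\geq ck$.
\end{itemize}
\end{theorem}

In the coordinates $(kN/n,M/n)$ the phase boundary is the straight segment from $(0,0)$ to $(\alpha_c,1)$. For vectors and matrices the boundary is curved.

\subsection{Byproduct: Nuclear Norm of a Gaussian Tensor}\label{sec2.4}

\begin{theorem}\label{thm3}
In probability, $\|G\|_*/m\to1/E_0$. Equivalently, $\|G\|_*\|G\|_\infty/|G|^2\to1$.
\end{theorem}

So a Gaussian tensor asymptotically attains equality in the duality of the two norms. For $p=2$ the last ratio tends to $16/(3\pi)$.

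\begin{remark}\rm
Recovery in Theorems \ref{thm1} and \ref{thm2} is asymptotic. We do not prove that the planted decomposition is exactly optimal at finite $N$, and we make no claim at the critical values. The nuclear norm is NP-hard to compute in the worst case \cite{FL}, so the results concern the estimator and not its running time.
\end{remark}

\subsection{Previous Results}\label{sec2.5}

{\noindent\bf Spiked Tensors.} For a bounded number of spikes, statistical thresholds were obtained by Lesieur, Miolane, Lelarge, Krzakala and Zdeborov\'a \cite{LMLKZ}, by Chen, Handschy and Lerman \cite{CHL}, and for one spherical spike by Jagannath, Lopatto and Miolane \cite{JLM}. Morsi and Rahman \cite{MR} reduced the fixed-rank problem of even order to rank one.

{\noindent\bf The Nuclear Norm.} Chandrasekaran, Recht, Parrilo and Willsky \cite{CRPW} proposed atomic norms for inverse problems and bounded the number of measurements by a Gaussian width. Amelunxen, Lotz, McCoy and Tropp \cite{ALMT} showed that this quantity locates a sharp transition. Yuan and Zhang \cite{YZ} used the tensor nuclear norm for completion. For random tensors of order three, the planted decomposition was shown to be exactly optimal up to rank about $N^{17/16}$ by Li, Prater, Shen and Tang \cite{LPST}, and up to rank $N^{3/2}/\operatorname{polylog}N$, in the asymmetric case, by Kivva and Potechin \cite{KP}. The latter certificate can be found in polynomial time.

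{\noindent\bf Other Related Works.} Ma, Shi and Steurer \cite{MSS} decompose random $3$-tensors of rank up to $N^{3/2}/\operatorname{polylog}N$ in polynomial time. Wein \cite{Wein} gives low-degree evidence that $N^{p/2}$ is the limit for efficient algorithms. Subexponential algorithms beyond that rank are studied in \cite{Beyond}.

\subsection{Our Approach}

As in \cite{CF,LPST,KP}, we certify optimality by a tensor $\xi$ that takes the value $s_r$ at $u_r$ and has a critical point there. Golfing schemes \cite{Gross} build certificates from independent batches of data. We impose the constraints one spike at a time, each correction preserving the earlier ones. We trim and pad the corrections so that they form a martingale whose conditional covariance is an exact multiple of a projection. Away from the spikes, $\xi$ is then dominated by a $p$-spin field of variance $\alpha/((1-\alpha)N)$. Its maximum stays below one when $E_0^2\alpha/(1-\alpha)<1$, that is, when $\alpha<\alpha_c$.

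The converse must rule out every certificate. We change the law of the spikes so that the martingale acquires an approximate critical point, of energy close to $E_0$, at a hidden location $x$. We then show that a regularized optimal certificate is also large at $x$. Two facts are needed. First, the posterior law of $x$ remains spread out; this comes from a smoothed form of Subag's second moment computation \cite{Subag}. Second, the tensor powers of a spread vector have almost the same second moments as those of a Gaussian vector (Lemma \ref{spread}).

\subsection{Structure of the Rest of the Paper}\label{sec2.7}

Section \ref{sec3} states two propositions on dual tensors, and Section \ref{sec4} deduces the theorems from them. Sections \ref{sec5} and \ref{sec6} treat the $p$-spin model and spread vectors. Section \ref{sec7} constructs the martingale. Sections \ref{sec8} and \ref{sec9} prove the two propositions.

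\section{Dual Tensors}\label{sec3}

Constants $c,C$ do not depend on $N$. Inside a statement that holds whp, $o(1)$ is a deterministic sequence. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ the trace norm.

\subsection{Notation and Standard Facts}

By Banach's theorem, $\|X\|_\infty$ is also the norm of $X$ as a multilinear form. So all derivatives of $X(\cdot)$ on the unit ball have multilinear norm at most $C\|X\|_\infty$, and
\begin{equation}\label{norms}
|X|\leq C\sqrt m\,\|X\|_\infty,\qquad\|X\|_*\leq C\sqrt m\,|X|.
\end{equation}
For two atoms, $\|X-X'\|_*\leq C|X-X'|$.

For a unit vector $x$ define $A_x:\mathcal S\to\R^N$ by
\[
A_xX=X(x)\,x+p^{-1/2}(I-xx^T)\nabla X(x).
\]
Then $A_xA_x^*=I$ and $A_x^*x=x^{\otimes p}$. If $R=x\cdot x'$, then $A_xA_{x'}^*$ acts as $R^{p-1}$ on $\{x,x'\}^\perp$. On the plane of $x,x'$, use the bases consisting of each point and its unit tangent toward the other. There it has the matrix
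\begin{equation}\label{gram}
\mathsf C=\begin{pmatrix}R^p&\sqrt{p(1-R^2)}\,R^{p-1}\\ \sqrt{p(1-R^2)}\,R^{p-1}&(p-1)R^{p-2}(1-R^2)-R^p\end{pmatrix}.
\end{equation}
In particular, $\|A_xA_{x'}^*\|\leq C|R|$ and $|A_xx'^{\otimes p}|\leq CR^2$.

Let $H$ be the orthogonal projection onto the space $\mathcal H$ of traceless symmetric tensors, that is, of harmonic forms. This space is irreducible under $O(N)$ and has dimension $n(1-O(N^{-2}))$. We have $\|HX\|_\infty\leq C\|X\|_\infty$ and $|(I-H)x^{\otimes p}|=O(N^{-1/2})$. By polarization and Schur's lemma, for $u$ uniform on the sphere,
\begin{equation}\label{schur}
\|(I-H)A_x^*\|=O(N^{-1/2}),\qquad\E A_u^*A_uH=\frac{1+O(1/N)}{m}H.
\end{equation}
When $k=O(m)$, both $\E|(I-H)T|^2$ and $\E|(I-H)G|^2$ are $o(m)$. We use concentration of measure and hypercontractivity on spheres and Gaussian spaces without comment.

\subsection{Existence and Non-existence}

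For $\alpha\in[0,1)$ and $\gamma\geq0$ put
\[
V(\gamma)=\frac{\gamma^2+\alpha}{1-\alpha}.
\]

\begin{prop}\label{exist}
Let $k/m\to\alpha\in(0,1)$ and $\gamma>0$, and assume $\theta:=E_0\sqrt{V(\gamma)}<1$. For any deterministic signs $s_r$ there is a random $\xi\in\mathcal H$ such that whp
\begin{itemize}
\item[$(i)$] $\max_r|\la\xi,U_r\ra-1|=o(1)$;
\item[$(ii)$] $|\xi(x)|\leq\theta+(1-\theta)\max_r|x\cdot u_r|+o(1)$ for all unit vectors $x$;
\item[$(iii)$] $|\xi|^2=(V(\gamma)+o(1))m$ and $\la\xi,G\ra=(\gamma+o(1))m$.
\end{itemize}
\end{prop}

In the other direction, for $\kappa,\lambda>0$ let $\eta$ be the maximizer of
\begin{equation}\label{eta}
\la X,H(\kappa^{-1}T+G)\ra-\frac\lambda2|X|^2\quad\text{over}\quad\|X\|_\infty\leq1.
\end{equation}

\begin{prop}\label{nonexist}
Let $k/m\to\alpha\in(0,1)$, or let $k=0$ and $\alpha=0$. The variables $\la\eta,G\ra/m$ and $|\eta|^2/m$ are whp within $o(1)$ of their means. Suppose that $\E\|T\|_*=k-o(m)$ along a sequence of $N$. Fix $\lambda$, and let $(\gamma,\omega)$ be a limit point of these two means as $N\to\infty$ along this sequence and then $\kappa\to0$. Then $\gamma\geq0$ and
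\[
V(\gamma)\leq\min(\omega,E_0^{-2}).
\]
\end{prop}

\section{Establishing the Main Theorems}\label{sec4}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}

\begin{lemma}\label{cover}
Let $k/m\to\alpha\in(0,\alpha_c)$ and $0<\delta<1/3$. Whp, $\|\sum_rd_rU_r\|_*\geq\delta^2k/2$ for all $d\in[-3k,3k]^k$ with at least $\delta k$ coordinates in $[-1,-\delta]$.
\end{lemma}

\begin{proof}
Fix $d$ and a set $S$ of $\lceil\delta k\rceil$ such coordinates. Condition on all signs and on the spikes outside $S$. Let $U_r'$ be conditionally independent copies of $U_r$. By the triangle inequality, the conditional mean of the norm is at least $\frac12\E\|\sum_{r\in S}d_r(U_r-U_r')\|_*$. This is at least $(1-o(1))\delta^2k$, by Proposition \ref{exist} applied to these $2|S|$ spikes. The norm is $C\sqrt k$-Lipschitz in $(u_r)_{r\in S}$, so it is below $2\delta^2k/3$ with probability at most $e^{-c\delta^4kN}$. A union bound over $S$ and a grid of mesh $1/k$ costs only $e^{Ck\log k}$.
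\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $\alpha<\alpha_c$. Then $E_0^2V(0)<1$, so Proposition \ref{exist} applies with a small $\gamma$. It gives $\|\xi\|_\infty\leq1+o(1)$ and $\la\xi,T\ra=k-o(k)$. Hence $\|T\|_*=k-o(k)$.

Write $o_\beta(1)$ for a quantity that vanishes as $N\to\infty$ and then $\beta\to\infty$. Let $T_\beta=\sum_jc_jX_j$ be optimal. By \eqref{norms}, $\|G\|_*\leq Cm$ whp, so
\[
\sum_jc_j=(1+o_\beta(1))k,\qquad\sum_jc_j\bigl(1-\la\xi,X_j\ra\bigr)=o_\beta(1)k.
\]
By $(i)$ and $(ii)$ of the proposition, an atom $X$ with $\la\xi,X\ra$ close to one is close to some $U_r$. Moving each $X_j$ to the nearest $U_r$ therefore has total cost $o_\beta(1)k$. It produces weights $w_r\geq0$ with $\|\sum_r(w_r-1)U_r\|_*=o_\beta(1)k$. By Lemma \ref{cover}, for large $\beta$ fewer than $\delta k$ of the weights are at most $1-\delta$. As their sum is $(1+o_\beta(1))k$, we get $\sum_r|w_r-1|\leq(4\delta+o_\beta(1))k$. This proves $(i)$.

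Let $\alpha_c<\alpha<1$. Then $V(\gamma)>E_0^{-2}$ for all $\gamma$, and Proposition \ref{nonexist} shows that $\liminf(k-\E\|T\|_*)/m>0$. This extends to $\alpha\geq1$ by the triangle inequality. Changing one spike changes $\|T\|_*$ by at most $2$, so $\|T\|_*\leq(1-c)k$ whp. Finally, every $X\neq0$ satisfies
\[
1-\frac{\|T\|_*}k\leq\Bigl\|\frac X{\|X\|_*}-\frac Tk\Bigr\|_*\leq C\err(X).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
The lower bound is $\|G\|_*\geq|G|^2/\|G\|_\infty$. For the upper bound take $k=0$ in \eqref{eta}. By \eqref{norms}, $\|G\|_*\leq\la\eta,G\ra+C\lambda m+o(m)$ whp. Proposition \ref{nonexist} gives $\gamma\leq1/E_0$. Let $\lambda\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We use Gordon's theorem \cite{Gordon}: if a set of unit vectors has Gaussian width at most $(1-c)\sqrt d$, then a uniformly random subspace of codimension $d$ misses it with probability tending to one as $d\to\infty$. We apply it conditionally on $T$. By Gaussian concentration, a width may be bounded through a bound on the supremum that holds whp. Note that
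\begin{equation}\label{angle}
\frac{\gamma^2}{V(\gamma)}=1-\alpha-\frac\alpha{V(\gamma)}\leq b^2:=1-\frac\alpha{\alpha_c}\quad\text{if }V(\gamma)\leq E_0^{-2},
\end{equation}
with equality when $V(\gamma)=E_0^{-2}$.

$(i)$ We may assume $M<n$. Take $\xi$ from Proposition \ref{exist}, with $\theta$ close to one. If $\|T+D\|_*\leq\|T\|_*$, then $\la\xi,D\ra\leq k\|\xi\|_\infty-\la\xi,T\ra=o(m)$. If also $|D|\geq\eps\sqrt m$, then
\[
\frac{\la G,D\ra}{|D|}\leq\Bigl|G-\frac{\gamma}{V(\gamma)}\xi\Bigr|+o(\sqrt m)=\sqrt m\Bigl(1-\frac{\gamma^2}{V(\gamma)}\Bigr)^{1/2}+o(\sqrt m).
\]
The squared width of the set of these directions is thus at most $n(\alpha/\alpha_c+\eps')$, with $\eps'$ as small as we wish. Since $M/n\to\mu\alpha>\alpha/\alpha_c$, the kernel of the measurements misses this set whp.

$(ii)$ Let $\mathcal K=\{X:\|X\|_\infty\leq1,\ \la X,T\ra\geq k-\eps m\}$. By convex duality, for a minimizer $\hat T$ there is $X$ in the span of the $W_i$ with $\|X\|_\infty\leq1$ and $\la X,\hat T\ra=\|\hat T\|_*$. If $|\hat T-T|\leq c\eps\sqrt m$, then $X\in\mathcal K$, by \eqref{norms} and Theorem \ref{thm1}. It suffices to show that the span misses $\mathcal K$ for some $\eps>0$.

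Fix $\lambda,\eps'>0$. Take $\kappa$ small and then $\eps$ much smaller. The definition of $\eta$, Proposition \ref{nonexist} and \eqref{angle} give, whp and for all $X\in\mathcal K$,
\[
\la X,G\ra-\frac\lambda2|X|^2\leq\la\eta,G\ra-\frac\lambda2|\eta|^2+\frac{\eps m}\kappa+o(m)\leq\Bigl(\frac{b^2}{2\lambda}+\eps'\Bigr)m.
\]
Here we used $\gamma-\lambda V/2\leq\gamma^2/(2\lambda V)$. On $\mathcal K$ the ratio $|X|/\sqrt m$ is bounded above and below. Choosing $\lambda$ near $b\sqrt m/|X|$ from a fixed finite grid, we find that the squared width of $\{X/|X|:X\in\mathcal K\}$ is at most $n(b^2+C\eps')$. The span has codimension $n-M$, and $1-\mu\alpha>b^2$. Gordon's theorem completes the proof.\qed

\section{Planting in the Pure $p$-spin Model}\label{sec5}

Fix $0<E<E_0$ and $0<a<1$. For a unit vector $x$, the tensor
\begin{equation}\label{plant}
G-(1-\sqrt{1-a})A_x^*A_xG+\sqrt aE\,x^{\otimes p}
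\end{equation}
has an approximate critical point at $x$. Its density with respect to the law of $G$ is
\[
L_x(G)=(1-a)^{-N/2}\exp\frac N2\bigl(|A_xG|^2-|g_x|^2\bigr),\qquad g_x=\frac{A_xG-\sqrt aEx}{\sqrt{1-a}}.
\]
Write $w_x=(x,g_x)\in\R^{2N}$, and let $dx$ be the uniform probability measure on the sphere.

\begin{lemma}\label{second}
We have $\iint\E L_xL_{x'}\,dx\,dx'\leq e^{o(N)}$. For small $\lambda>0$,
\[
\iint\E\bigl[L_xL_{x'}e^{\lambda Nw_x\cdot w_{x'}}\bigr]dx\,dx'\leq e^{N(\lambda^2+C\lambda^3)+o(N)}.
\]
The bounds are uniform for $a$ in compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
Let $j_x=\sqrt aA_xG+\sqrt{1-a}\,z_x$, with independent $z_x\sim\mathcal N(0,I/N)$. Then $L_x$ is the conditional density of $j_x$ at $Ex$ given $G$, divided by the unconditional density. So $\E L_xL_{x'}$ is the joint density of $(j_x,j_{x'})$ at $(Ex,Ex')$, divided by the product of the marginals. The cross-covariance is $aA_xA_{x'}^*/N$. By \eqref{gram}, $\E L_xL_{x'}\leq Ce^{N\psi(R)}$, where $R=x\cdot x'$, $\tau=aR^{p-2}$, and
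\[
\psi(R)=-\frac12\log(1-\tau^2R^2)+\frac{E^2R^2\tau(1-\tau)}{1-\tau^2R^2+(p-1)\tau(1-R^2)}.
\]
The last denominator is $\det(I+a\mathsf C)>0$. The law of $R$ adds $\frac12\log(1-R^2)$ to the exponent. With $z=R^2(1-\tau^2)/(1-R^2)$, the total exponent is
\[
\Psi(R)=-\frac12\log(1+z)+\frac{E^2z\tau}{(1+\tau)(1+z+(p-1)\tau)}.
\]
We claim that
\begin{equation}\label{psi}
\Psi(R)\leq-\frac12\Bigl(1-\frac{E^2}{E_0^2}\Bigr)\log(1+z)\leq-cR^2.
\end{equation}
This is clear for $\tau\leq0$. For $0<\tau<1$ we must show that
\[
\Bigl(p+z+\frac{1+z}\tau+(p-1)\tau\Bigr)\frac{\log(1+z)}z\geq2E_0^2.
\]
If $z\geq p-2$, the bracket decreases in $\tau\in(0,1]$, and at $\tau=1$ the inequality is \eqref{E0}. If $z<p-2$, put $y=\sqrt{1+z}$ and $y_*=\sqrt{p-1}$. The left side is at least
\[
\frac{(y+y_*)^2}{y}\cdot\frac{2\log y}{y-1/y}.
\]
Both factors decrease on $(1,y_*]$, and the value at $y_*$ is the case $z=p-2$, $\tau=1$. This proves \eqref{psi} and the first assertion.

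Reweighting by $L_xL_{x'}$ amounts to conditioning on $j_x=Ex$ and $j_{x'}=Ex'$. By \eqref{gram}, $(g_x,g_{x'})$ is then Gaussian with mean $O(R^2)$. Its covariance has norm $O(1/N)$, and equals $(I+O(R^2))/N$ off a four-dimensional invariant subspace. The exponent in the second assertion is therefore at most
\[
\sup_R\Bigl[\Psi(R)+\lambda R+\frac{\lambda^2}2+C\lambda(R^2+\lambda^2)\Bigr].
\]
By \eqref{psi} we may restrict to $|R|\leq C\lambda$, where $\Psi(R)=-R^2/2+O(\lambda^3)$.
\end{proof}

\begin{lemma}\label{several}
Fix $\ell$. Uniformly over signs $s_i$ and unit vectors $x_1,\ldots,x_\ell$ with pairwise inner products $o(1)$,
\[
\E\Bigl\|\Bigl(I-\sum_iA_{x_i}^*A_{x_i}\Bigr)HG+E_0\sum_is_ix_i^{\otimes p}\Bigr\|_\infty\leq E_0+o(1).
\]
\end{lemma}

\begin{proof}
Take $x$ uniform in \eqref{plant}. By Lemma \ref{second}, the resulting law has relative entropy $o(N)$ with respect to that of $G$. By Talagrand's transport inequality \cite{Tal}, their $W_2$ distance is $o(1)$. The same holds with $-E$ in place of $E$. For each $x$ the map \eqref{plant} is $1$-Lipschitz in $G$. So we may apply it $\ell$ times, with independent uniform points and the given signs, and remain within $o(1)$ of the law of $G$.

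Since $\|A_{x_i}A_{x_j}^*\|\to0$ for $i\neq j$, the cross terms in this composition are negligible. Let $a\uparrow1$ and $E\uparrow E_0$. This proves the bound for independent uniform $x_i$, with $G$ in place of $HG$. Replacing $G$ by $HG$ lowers the expectation, by Jensen's inequality. Finally, the expectation over $G$ is a rotation invariant and $O(1)$-Lipschitz function of $(x_i)$. It thus has the same value, up to $o(1)$, on all nearly orthonormal tuples.
\end{proof}

\section{Moments of Spread Vectors}\label{sec6}

For $w=(x,g)\in\R^{2N}$ set $\phi_0=Hx^{\otimes p}$ and $\phi_1=\sqrt p\,H(x^{\otimes(p-1)}\otimes g)$.

\begin{lemma}\label{spread}
Let $w$ be a random vector with $|w|\leq C$, and let $\Omega$ be an event of probability $1-o(1)$ on which $|w|^2=2+o(1)$. Let $(w',\Omega')$ be an independent copy. Assume that, for each $\lambda$ in a sequence decreasing to zero,
\begin{equation}\label{laplace}
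\E\bigl[1_\Omega1_{\Omega'}e^{\lambda Nw\cdot w'}\bigr]\leq e^{N(\lambda^2+C\lambda^3)+o(N)}.
\end{equation}
Then $\|\E\,\phi_i\phi_j^T-1_{i=j}H/n\|_1\to0$ for $i,j\in\{0,1\}$.
\end{lemma}

\begin{proof}
By symmetry and Schur's lemma, the conclusion holds for $z\sim\mathcal N(0,I_{2N}/N)$ in place of $w$. By duality it suffices to prove $\E f(w)-\E f(z)\to0$ for $f(y)=\la y^{\otimes p},\mathsf My^{\otimes p}\ra$, uniformly over $\|\mathsf M\|\leq1$.

Write $f=\E f(z)+\sum_{d=1}^ph_d$, where $h_d$ is the Hermite component of degree $2d$ for the law of $z$. Each $h_d$ is a fixed linear combination of Ornstein--Uhlenbeck averages of $f$. So $|h_d(y)|\leq C(1+|y|)^{2p}$, and all derivatives of $h_d$ have bounded multilinear norm on bounded sets.

The tensor $\E\nabla^{2d}f(z)$ is a sum of boundedly many terms, each obtained from $\mathsf M$ by $p-d$ contractions with $I/N$. We have $|\mathsf M|^2\leq CN^p$, and each contraction multiplies the squared Euclidean norm by at most $C/N$. Hence $|\E\nabla^{2d}f(z)|^2\leq CN^d$. This gives
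\[
\E h_d(z)^2\leq CN^{-d},\qquad\E|\nabla^jh_d(z)|^2\leq CN^{j-d}.
\]
The set $B$ of points $y$ with $|y|\leq2$ and $|\nabla^jh_d(y)|\leq N^{-1/4}$ for all $j<d$ thus has Gaussian measure at least $1/2$.

Define $\eps$ by $\lambda=\eps^2/(1-\eps^4)$, and let $y=\eps w+\sqrt{1-\eps^2}\,z$. By Mehler's formula, the density of $y$ on $\Omega$, relative to the law of $z$, has second moment
\[
(1-\eps^4)^{-N}\,\E\Bigl[1_\Omega1_{\Omega'}\exp\Bigl(\lambda Nw\cdot w'-\frac{\lambda\eps^2N}2(|w|^2+|w'|^2)\Bigr)\Bigr]\leq e^{C\eps^6N+o(N)}.
\]
The terms of order $\eps^4$ cancel here. Gaussian concentration and the Cauchy--Schwarz inequality now show that whp $y$ is within $C\eps^3$ of $B$. A Taylor expansion at a point of $B$ gives $|\E h_d(y)|\leq C\eps^{3d}+o(1)$. On the other hand, $\E h_d(y)=\eps^{2d}\E h_d(w)$. Divide by $\eps^{2d}$, and let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{The Interpolating Martingale}\label{sec7}

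Let $k/m\to\alpha\in[0,1)$ and $\gamma>0$. The signs may be deterministic or random. Put $k_0=\lceil m\rceil$ and write $G=k_0^{-1/2}\sum_{-k_0<r\leq0}G_r$, with independent copies $G_r$ of $G$. Time runs from $-k_0$ to $k$. Step $r\leq0$ reveals $G_r$. Step $r\geq1$ reveals $(u_r,s_r)$ and an auxiliary standard Gaussian vector. Let $\F_r$ be the resulting filtration, and $\E_r$ the conditional expectation under the original law $\p$.

A law $\Q$ is \emph{admissible} if its conditional densities $\varrho_r$ relative to $\p$ satisfy, for a fixed $C_0$,
\begin{equation}\label{admissible}
|\varrho_r-1|\leq N^{-1/4},\qquad\E_{r-1}(\varrho_r-1)^2\leq C_0N/m.
\end{equation}
Section \ref{sec8} needs only $\Q=\p$.

\subsection{The Remaining Subspace}

Let $\Pi_r$ be the orthogonal projection onto $\{X\in\mathcal H:A_{u_t}X=0\text{ for }1\leq t\leq r\}$, and let $\chi_r=1-\max(r,0)/m$. Put $B_r(x)=A_x\Pi_rA_x^*$. We say that $x$ is \emph{good at time $r$} if $\|B_r(x)-\chi_rI\|\leq N^{-1/8}$.

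Let $\mathcal X$ be the set of sums of at most $\log N$ tensors $H(x_1\otimes\cdots\otimes x_p)$ with $|x_i|\leq1$. We call such a sum \emph{short} if the number of terms is bounded independently of $N$.

\begin{lemma}\label{proj}
Let $\Q$ be admissible and $x$ a deterministic unit vector. Under $\Q$, whp for all $r$, the vectors $x$ and $u_{r+1}$ are good at time $r$, and
\begin{equation}\label{upperiso}
\la Z,\Pi_rZ\ra\leq\chi_r|Z|^2+N^{-1/9}\quad\text{for all }Z\in\mathcal X.
\end{equation}
\end{lemma}

\begin{proof}
For $r\leq0$ this follows from \eqref{schur}. Write $\delta=N^{-1/8}$. Stop when the set of bad points has measure above $N^{-10p}$, or just before a bad spike is inserted. At an earlier step, with $u=u_r$, $\Pi=\Pi_{r-1}$ and $\chi=\chi_{r-1}$,
\begin{equation}\label{update}
\Pi_{r-1}-\Pi_r=\Pi A_u^*B_{r-1}(u)^{-1}A_u\Pi.
\end{equation}
So $B_{r-1}(x)-B_r(x)$ lies between $Y/(\chi+\delta)$ and $Y/(\chi-\delta)$, where $Y=A_x\Pi A_u^*A_u\Pi A_x^*$. By \eqref{schur}, $\E_{r-1}Y=(1+O(1/N))B_{r-1}(x)/m$. The trace of $Y$ is a nonnegative polynomial in $u$ with mean at most $C/N$. It exceeds $N^{-3/4}$ with probability at most $e^{-N^c}$, and we discard the increment on this event. Passing to $\Q$ changes the conditional mean by a factor $1+O(N^{-1/4})$ in the semidefinite order.

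Up to negligible errors, $B_r(x)/b_r$ is therefore a matrix supermartingale, for a deterministic sequence
\[
b_r=\prod_{t=1}^r\Bigl(1-\frac{1-CN^{-1/4}}{m(\chi_{t-1}+\delta)}\Bigr)=\frac{\chi_r+\delta}{1+\delta}+O(N^{-1/4}).
\]
Its increments and its total predictable variation have norm $O(N^{-3/4})$. The matrix Freedman inequality \cite{Tropp} bounds the probability of a deviation of size $N^{-1/4}$ by $Ne^{-cN^{1/4}}$. The lower bound is the same with $-\delta$ in place of $\delta$. Since $\chi_r$ is bounded below, both bounds lie strictly inside $\chi_r\pm\delta$. Thus $x$ is good up to and including the stopping time, with probability $1-e^{-N^c}$. Integrating over $x$ and using Markov's inequality shows that whp we never stop.

Now fix $Z\in\mathcal X$ and put $X=\Pi_{r-1}Z$. By \eqref{update}, $\log\la Z,\Pi_rZ\ra$ decreases at step $r$ by at least $y_r/(m(\chi+\delta))$, where $y_r=m|A_uX|^2|X|^{-2}1_{\{u\text{ good}\}}$. (If $X=0$ there is nothing more to prove.) The variables $y_r$ are nonnegative, with conditional mean at least $1-CN^{-1/4}$ and bounded conditional second moment. The one-sided Bernstein inequality gives $\la Z,\Pi_rZ\ra\leq(\chi_r+C\delta)|Z|^2$ up to the stopping time, except with probability $e^{-cm\delta^2}\leq e^{-cN^{7/4}}$. The set $\mathcal X$ has a $1/N$-net of size $e^{CN\log^2N}$, and \eqref{upperiso} follows.
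\end{proof}

\subsection{Construction}

Let $K$ be a large constant and let $\delta_N\to0$; both are chosen below. Put $v_r=\gamma^2(1+r/k_0)$ for $r\leq0$, and
\[
v_r-v_{r-1}=\frac{(1+\delta_N)(1+v_{r-1})}{m\chi_{r-1}}\quad\text{for }r\geq1.
\]
Then $1+v_r=(1+\gamma^2)/\chi_r+o(1)$ for $r\geq0$, so $v_k\to V(\gamma)$.

Let $\bar X$ denote $X$ arranged as an $N\times N^{p-1}$ matrix. We build $\xi_r\in\mathcal H$, starting from $\xi_{-k_0}=0$. Time $r$ is \emph{regular} if \eqref{upperiso} holds and
\begin{equation}\label{regular}
\|\xi_r\|_\infty\leq K,\qquad\Bigl|\bar\xi_r\bar\xi_r^T-\frac{v_rm}NI\Bigr|\leq N^{-1/20}\frac m{\sqrt N}.
\end{equation}
The second condition implies $|\xi_r|^2=(v_r+o(1))m$. At the first irregular time we freeze the process. For $r\geq1$, the correction required at the new spike is
\[
F_r=HA_{u_r}^*\bigl(s_ru_r-A_{u_r}\xi_{r-1}\bigr).
\]

\begin{lemma}\label{step}
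Let $r\geq1$ and suppose time $r-1$ is regular. Conditionally on $\F_{r-1}$ and $s_r$, the mean of $F_r$ is $-(1+O(1/N))\xi_{r-1}/m$, and
\begin{itemize}
\item[$(i)$] $\|\la Z,F_r-\E F_r\ra\|_{L^q}\leq CK(q/N)^{p/2}|Z|$ for all $Z\in\mathcal H$ and $q\geq2$, where $C=C(p)$;
\item[$(ii)$] $\|\Cov F_r-(1+v_{r-1})H/n\|_1=o(1)$, uniformly in the past and in $\delta_N\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Drop the indices. The mean is given by \eqref{schur}. For $Z\in\mathcal H$,
\begin{equation}\label{F}
\la Z,F\ra=\bigl(s+(p-1)\xi(u)\bigr)Z(u)-\la Z,u^{\otimes(p-1)}\otimes\nabla\xi(u)\ra.
\end{equation}

$(i)$ Hypercontractivity handles the first term. The second is $KP(w)$, where $P(x,g)=\la Z,x^{\otimes(p-1)}\otimes g\ra$ and $w=(u,\nabla\xi(u)/K)$ is a $C$-Lipschitz function of $u$. For a smooth $\Phi$ with values in a Euclidean space, the moment form of the logarithmic Sobolev inequality gives
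\[
\|\Phi(w)-\E\Phi(w)\|_{L^q}\leq C\sqrt{q/N}\,\bigl\||\nabla\Phi(w)|\bigr\|_{L^q}.
\]
As in \cite{AW}, we apply this to $P,\nabla P,\ldots,\nabla^{p-1}P$. For $1\leq j<p$, each entry of $\nabla^jP(w)$ is a harmonic form of positive degree in $u$, or a sum of products of harmonic forms of the different degrees $p-1-j$ and $p-1$. Hence $\E\nabla^jP(w)=0$. Since $|\nabla^pP|\leq C|Z|$, $(i)$ follows.

$(ii)$ Now take $w=(u,g)$ with $g=\nabla\xi(u)/\sqrt{pv}$. Since $\E\xi(u)^2=O(1/N)$, \eqref{F} gives $F=s\phi_0-\sqrt v\,\phi_1+o(1)$ in $L^2$. It suffices to check the hypotheses of Lemma \ref{spread}.

The coordinates of $g$ are harmonic of degree $p-1\geq2$. So $\E w=0$, the vectors $u$ and $g$ are uncorrelated, and $\Cov g$ is proportional to $\bar\xi\bar\xi^T$. By \eqref{regular}, $|w|^2=2+o(1)$ whp, and $f=w\cdot w'$ has mean zero and variance $(2+o(1))/N$.

Write $u=z/|z|$ and $u'=z'/|z'|$ with $z,z'\sim\mathcal N(0,I/N)$. Multiply $f$ by a smooth radial cutoff that equals one when $|z|,|z'|\in[1/2,2]$. For small $\lambda$ this changes $\E e^{\lambda Nf}$ by $o(1)$. Now $f$ has bounded first and second derivatives. Let $\Gamma=\int_0^\infty e^{-t}\nabla f\cdot P_t\nabla f\,dt$, where $P_t$ is the Ornstein--Uhlenbeck semigroup. It is bounded and Lipschitz, with mean $2+o(1)$. Gaussian integration by parts gives
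\[
\frac d{d\lambda}\log\E e^{\lambda Nf}=\lambda N\,\E^\lambda\Gamma,
\]
where $\E^\lambda$ is the law tilted by $e^{\lambda Nf}$. This law has relative entropy $O(\lambda^2N)$, so $\E^\lambda\Gamma\leq\E\Gamma+C\lambda$. Integrating gives \eqref{laplace}.
\end{proof}

Choose $\delta_N\to0$ so that the error in $(ii)$ is at most $\delta_N^2$. Let $\Pi'\preceq\Pi_{r-1}$ be the spectral projection of $\Pi_{r-1}(\Cov F_r)\Pi_{r-1}$, within the range of $\Pi_{r-1}$, onto the eigenvalues at most $(1+\delta_N)(1+v_{r-1})/n$. Then $\tr(\Pi_{r-1}-\Pi')=o(n)$. Until the process is frozen, set $\xi_r=\xi_{r-1}+\Delta_r$, where
\[
\Delta_r=\gamma k_0^{-1/2}HG_r\quad(r\leq0),\qquad\Delta_r=\chi_{r-1}^{-1}\Pi'(F_r-\E_{r-1}F_r)+\zeta_r\quad(r\geq1).
\]
Here $\zeta_r$ is a conditionally independent centered Gaussian tensor, chosen so that
\begin{equation}\label{cov}
\Cov(\Delta_r\mid\F_{r-1})=\frac{v_r-v_{r-1}}{N\chi_{r-1}}\,\Pi_{r-1}.
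\end{equation}
The definition of $\Pi'$ makes this possible, and $(ii)$ gives $\E_{r-1}|\zeta_r|^2=o(1)$. Identity \eqref{cov} also holds for $r\leq0$. Under $\p$, $\xi_r$ is a martingale, and $\Delta_r$ remains centered given $s_r$.

By $(i)$, for bounded $|Z|$ we have $\p(|\la Z,\Delta_r\ra|>y\mid\F_{r-1})\leq C\exp(-cN(y/K)^{2/p})$. Put $Y=N\la Z,\Delta_r\ra$. If $by_0^{1-2/p}\leq cK^{-2/p}$, then for each fixed $j$,
\begin{equation}\label{moment}
\E_{r-1}\bigl[|Y|^je^{b|Y|};\,|Y|\leq y_0N\bigr]=O\bigl((N/m)^{j/2}\bigr).
\end{equation}
Since $p\geq3$, we have $N/m\to0$. So third order terms are negligible in expansions of the truncated exponential.

\subsection{The Process Is Not Frozen}

\begin{lemma}\label{notfrozen}
Let $K$ be large in terms of $p,\alpha,\gamma,C_0$. Under an admissible law, whp all times are regular and
\begin{equation}\label{jump}
\la Z,\Delta_r\ra=\la Z,F_r\ra+o(1)\quad\text{for all }r\geq1\text{ and all short }Z.
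\end{equation}
Consequently, $\max_r|A_{u_r}\xi_k-s_ru_r|=o(1)$.
\end{lemma}

\begin{proof}
{\bf Step 1: The increments.} Let time $r-1$ be regular, with $r\geq1$. The form $\mathfrak d(Z)=\chi_{r-1}|Z|^2-\la Z,\Pi'Z\ra$ is at least $-o(1)$ on $\mathcal X$. Since $\tr\Pi'\geq n(\chi_{r-1}-o(1))$, Lemma \ref{step} gives $\E_{r-1}\mathfrak d(F_r)=o(1)$. By concentration, outside an event of probability $e^{-\sqrt N}$,
\[
\mathfrak d(F_r)=o(1),\qquad|\zeta_r|=o(1),\qquad|A_{u_r}\xi_{r-1}|+|\Delta_r|\leq C_1,
\]
where $C_1$ does not depend on $K$. The tensor $F_r$ is short. Since $\mathfrak d(F_r+tZ)\geq-o(1)$ for $|t|\leq1$, the associated bilinear form satisfies $\mathfrak d(F_r,Z)=o(1)$. This is \eqref{jump}. Taking $Z=HA_{u_r}^*h$ with $|h|=1$ gives $|A_{u_r}\xi_r-s_ru_r|=o(1)$. All later increments lie in the kernel of $A_{u_r}$. The bound $|\Delta_r|\leq C_1$ also holds for $r\leq0$.

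{\bf Step 2: The maximum.} Fix a unit vector $x$ and put $Y=N\Delta_r(x)1_{\{|\Delta_r(x)|\leq C_1\}}$. Take $b=c'K^{-2/p}$, so that \eqref{moment} applies with $y_0=C_1$. By \eqref{admissible} and \eqref{cov}, the conditional $\Q$-mean of $e^{bY}$ is at most $1+CbN/m$ for large $N$, with $C$ independent of $K$. So the sum of the truncated increments ever exceeds $K/2$ in absolute value with probability at most $2e^{-bN(K/2-C)}$. As $bK\to\infty$ with $K$, a union bound over a $1/(2p)$-net gives the first condition in \eqref{regular}.

{\bf Step 3: The Gram matrix.} The increment of $\bar\xi\bar\xi^T$ is $\bar\xi\bar\Delta^T+\bar\Delta\bar\xi^T+\bar\Delta\bar\Delta^T$. Its conditional second moment is $O(1)$, by \eqref{cov} and Lemma \ref{step} $(i)$. The martingale part is thus $O(\sqrt m)$ in $L^2$. Under $\Q$, the conditional mean of $\Delta_r$ has norm $O(1/m)$, by \eqref{admissible} and \eqref{cov}. So the first two terms have total drift $O(\sqrt m)$.

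The $\p$-mean of the third term is $(v_r-v_{r-1})\mathsf P/(N\chi_{r-1})$, where $\mathsf P$ is the partial trace of $\Pi_{r-1}$ over $p-1$ indices. Apply \eqref{upperiso} to $H(x\otimes e_{i_2}\otimes\cdots\otimes e_{i_p})$ and sum over the indices. This gives $\mathsf P\preceq(\chi_{r-1}+CN^{-1/9})mI$. Also $\tr\mathsf P\geq n(\chi_{r-1}-CN^{-2})$. Together these imply $|\mathsf P-\chi_{r-1}mI|\leq CN^{-1/18}m\sqrt N$. Passing to $\Q$ changes this positive term by a factor $1+O(N^{-1/4})$. Summing over the steps and using Doob's inequality gives the second condition in \eqref{regular}. Lemma \ref{proj} supplies \eqref{upperiso}.
\end{proof}

\section{Proof of Proposition \ref{exist}}\label{sec8}

Take $\xi=\xi_k$. Lemma \ref{notfrozen} gives $(i)$ and the value of $|\xi|^2$. Whp $\xi_0=\gamma HG$, and by \eqref{cov} the martingale $\la\xi_r-\xi_0,G\ra$ has variance $O(m/N)$. This gives $(iii)$. It remains to prove $(ii)$.

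Fix $\kappa>0$ and a $\kappa$-net $\mathcal N$ of the sphere with $|\mathcal N|\leq(3/\kappa)^N$. Since $\|\xi\|_\infty\leq K$, it suffices to prove $(ii)$ on $\mathcal N$ with error $O(\kappa)$. We choose $b$ large, then $\nu\in(0,1)$ small, then $y_0$ so that \eqref{moment} holds with $3b$, and finally $\eps$ small.

{\bf Step 1: Removing the nearby spikes.} Whp $\max_{r\neq t}|u_r\cdot u_t|=o(1)$. Then $S(x)=\{r:|x\cdot u_r|>\eps\}$ has at most $2/\eps^2$ elements. For $|S|\leq2/\eps^2$ put
\[
Z_S(x)=H\Bigl(I-\sum_{r\in S}A_{u_r}^*A_{u_r}\Bigr)x^{\otimes p},\qquad a_S(x)=\sum_{r\in S}s_r(x\cdot u_r)^p.
\]
The tensor $Z_S(x)$ is short and has norm at most $2$. By Lemma \ref{notfrozen},
\begin{equation}\label{split}
\xi(x)=\la\xi,Z_S(x)\ra+a_S(x)+o(1).
\end{equation}
Let $S=S(x)$. By \eqref{gram}, $|A_{u_r}Z_S(x)|$ is $o(1)$ for $r\in S$ and at most $C\eps^2$ otherwise. By \eqref{jump} the same bounds hold for $|\la\Delta_r,Z_S(x)\ra|$. For $r\leq0$ this quantity is $o(1)$. Hence whp $\la\xi,Z_S(x)\ra=h_S(x)+o(1)$ whenever $S=S(x)$, where
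\[
h_S(x)=\sum_{r\notin S}\la\Delta_r,Z_S(x)\ra\,1_{\{|\la\Delta_r,Z_S(x)\ra|\leq y_0\}}.
\]

{\bf Step 2: Gaussian comparison.} Fix a deterministic $S$ and condition on nearly orthogonal values of $(u_r)_{r\in S}$. This does not change the conditional law of the steps $r\notin S$. For $h\in\R^{\mathcal N}$ define
\[
\Phi(h)=\Bigl(\sum_{x\in\mathcal N}\sum_{\sigma=\pm1}e^{\sigma bN(h(x)+\theta a_S(x))}\Bigr)^\nu.
\]
Let $[\,\cdot\,]$ denote the average over two independent samples $Z,Z'$ of $\sigma Z_S(x)$, drawn with weights proportional to the terms of this sum. Let $\mathsf c$ be the conditional covariance form of $\Delta_r$. By Taylor's formula and \eqref{moment}, adding the $r$th truncated increment to $h$ multiplies $\Phi(h)$, in conditional mean, by
\[
1+\frac{\nu b^2N^2}2\Bigl[\nu\,\mathsf c(Z)+\frac{1-\nu}2\,\mathsf c(Z-Z')\Bigr]+O\bigl((N/m)^{3/2}\bigr),
\]
uniformly in $h$. The same expansion holds for the Gaussian increment $\sqrt{v_r-v_{r-1}}\,G$. By \eqref{cov} and \eqref{upperiso}, on short tensors $\mathsf c$ is at most the Gaussian covariance plus $o(1/n)$. This remains true after freezing. Replacing the increments one at a time, starting from the last, we get
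\[
\E\Phi(h_S)\leq e^{o(N)}\,\E\Phi\bigl(\sqrt{V(\gamma)}\,\la G,Z_S(\cdot)\ra\bigr)\leq(2|\mathcal N|)^\nu e^{\nu bN\theta+C\nu^2b^2N+o(N)}.
\]
The last inequality follows from Lemma \ref{several} and Gaussian concentration. For $b$ large and $\nu b$ small, Markov's inequality gives
\[
\max_{x\in\mathcal N}|h_S(x)+\theta a_S(x)|\leq\theta+\kappa
\]
with probability $1-e^{-cN}$. There are polynomially many sets $S$, so whp this holds for all of them.

By \eqref{split}, $|\xi(x)|\leq\theta+\kappa+(1-\theta)|a_{S(x)}(x)|+o(1)$ on $\mathcal N$. Finally, near orthogonality gives $|a_{S(x)}(x)|\leq(1+o(1))\max_r|x\cdot u_r|$.\qed

\section{Proof of Proposition \ref{nonexist}}\label{sec9}

\subsection{Regularity of the Dual Optimizer}

The tensor $\eta$ is the projection of $\lambda^{-1}H(\kappa^{-1}T+G)$ onto a symmetric convex set. So it is a Lipschitz function of this tensor, $\E\eta=0$, and $\E\la\eta,G\ra\geq0$ by Gaussian integration by parts. By \eqref{norms}, $|\eta|^2\leq Cm$.

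If two inputs differ in $\ell$ spikes, the optimality conditions give
\[
\lambda|\eta-\eta'|^2\leq C\ell/\kappa+|\eta-\eta'|\,|G-G'|.
\]
Consider a law of the input with relative entropy $O(N)$ with respect to $\p$. By the transport inequalities of Marton and Talagrand \cite{Marton,Tal}, it can be coupled with $\p$ so that $\E(\ell+|G-G'|^2)=o(m)$. Therefore
\begin{equation}\label{stable}
\text{such a change of law moves the means of }\la\eta,G\ra,\ |\eta|^2,\ \la\eta,T\ra\text{ by }o(m).
\end{equation}
Conditioning on an event of constant probability is such a change, which proves the concentration statement. So is following an admissible law up to time $r$ and $\p$ afterwards.

Let $e_r=|A_{u_r}\eta-s_ru_r|^2$. The function $1-s_r\eta(\cdot)$ is nonnegative on the sphere and has bounded second derivatives, so $e_r\leq C(1-\la\eta,U_r\ra)$. Optimality in \eqref{eta} and the assumption $\E\|T\|_*=k-o(m)$ then give
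\begin{equation}\label{defect}
\E\sum_re_r\leq C\kappa m+o(m),
\end{equation}
with $C$ independent of $\kappa$.

Fix $\alpha'\in(0,\alpha)$ and let $k'=\lfloor\alpha'm\rfloor$. If $k=0$, take $\alpha'=k'=0$. Put $\eta_r=\E_r\eta$ and $D_r=\eta_r-\eta_{r-1}$. Let $\tilde D_r=D_r-\E[D_r\mid\F_{r-1},s_r]$ for $r\geq1$, and $\tilde D_r=D_r$ for $r\leq0$.

The function $\eta$ is symmetric in the spikes. For $r\geq1$, consider its first order Hoeffding components in the $k-r+1$ unrevealed spikes. They are orthogonal and identically distributed. Hence $\E_{r-1}|D_r|^2\leq Cm/(k-r+1)$, and for any $\F_{r-1}$-measurable linear map $\mathsf L$,
\begin{equation}\label{hoeffding}
(k-r+1)\,\E_{r-1}|\mathsf L\tilde D_r|^2\leq\E_{r-1}\bigl|\mathsf L\eta-\E[\mathsf L\eta\mid\F_{r-1},s_r,\ldots,s_k]\bigr|^2.
\end{equation}

\begin{lemma}\label{Dcov}
For $r\leq k'$, $\Cov(\tilde D_r\mid\F_{r-1})\preceq C_\kappa I/n$.
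\end{lemma}

\begin{proof}
For $r\leq0$ this is the Gaussian Poincar\'e inequality. For $r\geq1$ take $\mathsf L=\la Z,\cdot\ra$ in \eqref{hoeffding}. The Poincar\'e inequality on a product of spheres bounds the right side by $C_\kappa N^{-1}|Z|^2\,\E\|\sum_{t\leq k}HA_{u_t}^*A_{u_t}H\|$. We show that this expectation is bounded.

The slices of a traceless tensor are traceless. So the norm is at most $p\|\sum_t\psi_t\psi_t^T\|$, where $\psi_t$ is the traceless part of $u_t^{\otimes(p-1)}$. After scaling, the $\psi_t$ are independent centered isotropic vectors of constant length, in a dimension $d\sim pm$. Their one-dimensional marginals have bounded eighth moments. By Tikhomirov's theorem \cite{Tikh}, the sample covariance of $2d$ such vectors has bounded norm with probability at least $1-1/d$. On the remaining event, use $\|\sum_t\psi_t\psi_t^T\|\leq k$.
\end{proof}

\subsection{Hiding a Maximum in the Martingale}

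Run the construction of Section \ref{sec7} up to time $k'$, with a parameter $\gamma_0>0$ in place of $\gamma$. Then $v_{k'}\to v:=(\gamma_0^2+\alpha')/(1-\alpha')$. Fix $v_*>v$ and $0<E<E_0$. For a unit vector $x$ let
\[
J_r=A_x\xi_r,\qquad\Theta_r=\frac{A_x^*(E\sqrt{v_*}\,x-J_{r-1})}{v_*-v_{r-1}}.
\]
We replace $\Theta_r$ by zero if its norm exceeds a large constant depending only on $E,v,v_*$. Let $Y_r$ be $N\la\Theta_r,\Delta_r\ra$, replaced by zero if it exceeds $N^{-1/4}/2$ in absolute value. That event has conditional probability at most $e^{-N^c}$. Define $\Q^x$ by the densities
\[
\varrho_r=1+Y_r-\E[Y_r\mid\F_{r-1},s_r],
\]
with no sign in the conditioning when $r\leq0$. By \eqref{cov}, this law is admissible with $C_0$ independent of $K$.

Let $\Q$ be the law obtained by drawing $x$ uniformly and then the data from $\Q^x$. At time $r$, evaluate $L_x$ and $w_x=(x,g_x)$ of Section \ref{sec5} at the tensor $\xi_r/\sqrt{v_r}$, with $a=v_r/v_*$.

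\begin{lemma}\label{posterior}
Suppose $r=r_N\leq k'$ and $v_r$ is bounded away from zero. Under $\Q$, whp $x\cdot g_x=o(1)$ and $|g_x|=1+o(1)$. Set $g_x=0$ when this fails. Then the conditional law of $w_x$ given $\F_r$ satisfies the conclusion of Lemma \ref{spread}, in $\Q$-probability.
\end{lemma}

\begin{proof}
{\bf Step 1: One point.} Work under $\Q^x$. By Lemmas \ref{proj} and \ref{notfrozen}, whp all times are regular and $x$ is good. Put $\tilde J_t=J_t-Ev_tx/\sqrt{v_*}$. By \eqref{cov}, its increment has conditional mean
\[
-\frac{v_t-v_{t-1}}{v_*-v_{t-1}}\tilde J_{t-1}+o(1/m).
\]
The increment has mean square $v_t-v_{t-1}+o(1/m)$ and covariance of norm $O(1/n)$. So the martingale parts of $x\cdot\tilde J_t$ and $|\tilde J_t|^2$ are $o(1)$. Solving the resulting linear recursions gives, whp and uniformly in $t$,
\[
x\cdot\tilde J_t=o(1),\qquad|\tilde J_t|^2=v_t(1-v_t/v_*)+o(1).
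\]
These are the claims on $g_x$. They also show that $\Theta_t$ is not cut off.

Let $\Lambda(x)=\prod_{t\leq r}\varrho_t$. Its logarithm has fluctuations of order $\sqrt N$, so whp
\[
\frac{\log\Lambda(x)}N=\frac12\sum_{t\leq r}(v_t-v_{t-1})|\Theta_t|^2+o(1)=\frac12\int_0^a\Bigl(E^2+\frac y{1-y}\Bigr)dy+o(1).
\]
The integral term is $\frac12(aE^2-a-\log(1-a))$, which equals $N^{-1}\log L_x+o(1)$. Let $\Omega_x\in\F_r$ be the event that all these estimates hold up to time $r$ and that $|A_x\Delta_t|\leq N^{-1/4}$ for $t\leq r$. Then $\Q^x(\Omega_x)\to1$, and $\Lambda(x)\leq e^{o(N)}L_x$ on $\Omega_x$.

{\bf Step 2: Two points.} Work under $\p$, and fix $x,x'$ and a small $\lambda'>0$. Write
\[
L_xL_{x'}e^{\lambda'Nw_x\cdot w_{x'}}=e^{Nq(\mathsf A\xi_r)},\qquad\mathsf A=(A_x,A_{x'}).
\]
Since $a$ is bounded away from zero, $q$ is a concave quadratic function. Define $q_t$ by $e^{Nq_t(y)}=\E e^{Nq(y+\sqrt{v_r-v_t}\,\mathsf AG)}$. These are concave quadratics, with bounded Hessians and with bounded gradients on bounded sets.

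Suppose time $t-1$ is regular and both points are good. The form $\chi_{t-1}|Z|^2-\la Z,\Pi_{t-1}Z\ra$ is at least $-o(1)$ on $\mathcal X$. It is $o(1)$ at $HA_x^*h$ and at $HA_{x'}^*h$ for $|h|\leq1$. As in Lemma \ref{notfrozen}, its cross terms are $o(1)$ too. So the covariance of $\mathsf A\Delta_t$ equals that of $\sqrt{v_t-v_{t-1}}\,\mathsf AG$, up to $o(1/n)$ in operator norm. A second order expansion, justified by \eqref{moment} and concavity, gives
\[
\E_{t-1}\bigl[e^{Nq_t(\mathsf A\xi_t)};\,|\mathsf A\Delta_t|\leq2N^{-1/4}\bigr]\leq e^{Nq_{t-1}(\mathsf A\xi_{t-1})+o(N/m)}.
\]
Iterate this, integrate over the two points, and apply Lemma \ref{second}. We obtain
\[
\E\mathcal I\leq e^{N(\lambda'^2+C\lambda'^3)+o(N)},\qquad\mathcal I:=\iint\Lambda(x)\Lambda(x')1_{\Omega_x}1_{\Omega_{x'}}e^{\lambda'Nw_x\cdot w_{x'}}dx\,dx'.
\]

{\bf Step 3: The posterior.} Under $\Q$, the data up to time $r$ have density $\mathcal Z=\int\Lambda(x)\,dx$, and the posterior density of $x$ is $\Lambda(x)/\mathcal Z$. For any $y>0$,
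\[
\Q(\mathcal I/\mathcal Z^2>y)\leq\Q(\mathcal Z<e^{-\sqrt N})+e^{\sqrt N}y^{-1}\E\mathcal I,
\]
and the first term is at most $e^{-\sqrt N}$. Thus the posterior satisfies \eqref{laplace} whp, for each small $\lambda'$. Lemma \ref{spread} applies almost surely along subsequences.
\end{proof}

\subsection{Completing the Proof}

Put $\rho_r=\E_\Q\la\eta_r,\xi_r\ra/m$ and $\mathsf M_r=\E_{r-1}[\tilde D_r\Delta_r^T]$. By Lemma \ref{Dcov} and \eqref{cov}, $\|\mathsf M_r\|\leq C_\kappa/n$. Under $\Q^x$, the conditional means of $D_r$ and $\Delta_r$ have norm $O(1/m)$. Here we use that $\varrho_r-1$ is centered given $s_r$. Since $|\eta_{r-1}|$ and $|\xi_{r-1}|$ are of order $\sqrt m$,
\begin{equation}\label{rho}
\rho_r-\rho_{r-1}=\frac{\E_\Q\tr\mathsf M_r+o(1)}m.
\end{equation}
All $o(1)$ terms below refer to $N\to\infty$ with $\kappa$ fixed.

{\bf Step 1: The value of $\eta$ at the hidden point.} By the definition of $\varrho_r$, the conditional $\Q^x$-mean of $D_r(x)$ is $N\la x^{\otimes p},\mathsf M_r\Theta_r\ra+o(1/m)$. Suppose $v_{r-1}$ is bounded away from zero, and form $\phi_0,\phi_1$ from $w_x$ at time $r-1$. Whp
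\[
x^{\otimes p}=\phi_0+o(1),\qquad H\Theta_r=\frac E{\sqrt{v_*}}\phi_0-c_r\phi_1+o(1),
\]
with deterministic bounded $c_r$. The operator $\mathsf M_r$ is $\F_{r-1}$-measurable and does not depend on $x$. We may therefore average over $x$ given $\F_{r-1}$. Lemma \ref{posterior} gives
\[
\E_\Q D_r(x)=\frac E{\sqrt{v_*}}\cdot\frac{\E_\Q\tr\mathsf M_r}m+o(1/m).
\]
The initial steps with $v_{r-1}\leq\eps$ contribute $O(\eps)$ to both sides, and we let $\eps\to0$ after $N\to\infty$. Summing and using \eqref{rho},
\[
\frac E{\sqrt{v_*}}\rho_{k'}=\E_\Q\eta_{k'}(x)+o(1)\leq1+o(1).
\]
Also, by the Cauchy--Schwarz inequality and \eqref{stable}, $\rho_{k'}^2\leq v\,\E|\eta|^2/m+o(1)$. Thus
\begin{equation}\label{rhoupper}
\rho_{k'}\leq\min\Bigl(\frac{\sqrt{v_*}}E,\ \sqrt{v\,\E|\eta|^2/m}\Bigr)+o(1).
\end{equation}

{\bf Step 2: The correlation of $\eta$ with the martingale.} By \eqref{stable}, $\rho_0=\gamma_0\E\la\eta,G\ra/m+o(1)$. Let $1\leq r\leq k'$, and put $\bar e=\E_{r-1}\sum_te_t/m$. By \eqref{stable} and \eqref{defect}, $\E_\Q\bar e\leq C\kappa+o(1)$. In this step, constants do not depend on $\kappa$. We may assume that the past is regular and that all earlier spikes were good when inserted. Then
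\[
\chi_{r-1}\tr\mathsf M_r=\E_{r-1}\la D_r,F_r\ra-\E_{r-1}\la\tilde D_r,(H-\Pi_{r-1})F_r\ra+o(1).
\]
By symmetry, $\E_{r-1}e_r\leq C\bar e$. Hence $A_{u_r}D_r$ equals $s_ru_r-A_{u_r}\eta_{r-1}$ up to $C\sqrt{\bar e}$ in $L^2$. Averaging over the sign and using \eqref{schur},
\[
\E_{r-1}\la D_r,F_r\ra=1+\frac{\la\eta_{r-1},\xi_{r-1}\ra}m+O(\sqrt{\bar e})+o(1).
\]

For the second term, note that $H-\Pi_{r-1}$ projects onto the range of $\mathsf K=\sum_{t<r}HA_{u_t}^*A_{u_t}H$. By successive Schur complements, the product of the nonzero eigenvalues of $\mathsf K$ is $\prod_{t<r}\det B_{t-1}(u_t)\geq e^{-Cn}$. Their sum is at most $n$. So for $0<y<1$, at most $Cn/\log(1/y)$ of them are below $y$. By Lemma \ref{step} $(ii)$, the part of $F_r$ in the corresponding eigenspaces has mean square at most $C/\log(1/y)+o(1)$.

Next, apply \eqref{hoeffding} with $\mathsf L=(A_{u_t})_{t<r}$. This gives $\E_{r-1}\sum_{t<r}|A_{u_t}\tilde D_r|^2\leq C\bar e$. By Lemma \ref{Dcov} and \eqref{schur}, $\E_{r-1}\sum_{t<r}|A_{u_t}(I-H)\tilde D_r|^2=o(1)$. Hence $\E_{r-1}\la\tilde D_r,\mathsf K\tilde D_r\ra\leq C\bar e+o(1)$, and
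\[
\bigl|\E_{r-1}\la\tilde D_r,(H-\Pi_{r-1})F_r\ra\bigr|\leq\frac C{\sqrt{\log(1/y)}}+C\sqrt{\bar e/y}+o(1).
\]
Take $y=\sqrt\kappa$ and return to \eqref{rho}. We find that
\[
m(\rho_r-\rho_{r-1})-\frac{1+\rho_{r-1}}{\chi_{r-1}}
\]
tends to zero, uniformly in $r$, as $N\to\infty$ and then $\kappa\to0$. Along the sequence that defines $(\gamma,\omega)$, it follows that $1+\rho_{k'}\to(1+\gamma_0\gamma)/(1-\alpha')$.

{\bf Step 3: Conclusion.} Insert this limit in \eqref{rhoupper}, and let $v_*\downarrow v$ and $E\uparrow E_0$. We obtain
\[
\frac{\gamma_0\gamma+\alpha'}{1-\alpha'}\leq\Bigl(\frac{\gamma_0^2+\alpha'}{1-\alpha'}\Bigr)^{1/2}\min\bigl(E_0^{-1},\sqrt\omega\bigr).
\]
Letting $\alpha'\to\alpha$ and $\gamma_0\to\gamma$ gives $V(\gamma)\leq\min(\omega,E_0^{-2})$.\qed

\end{document}
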